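# Powers of Hamilton cycles in Kneser graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Merino, Mütze and Namrata proved that every connected Kneser graph K(n,k) with n ≥ 2k+1, other than the Petersen graph, has a Hamilton cycle. We show that, for all sufficiently large n and all k and r, it contains the r-th power of a Hamilton cycle whenever n ≥ (r+1)(k+7). The condition n ≥ (r+1)k is necessary, and the best previous sufficient condition was roughly n ≥ (r+1)k². For k ≥ C log n we prove Katona's conjecture that K(n,k) contains the (⌊n/k⌋−2)-th power of a Hamilton cycle. We determine the largest possible power exactly for almost all pairs (n,k), and asymptotically whenever n/k → ∞.

## 1. Introduction

The Kneser graph K(n,k) has the k-subsets of [n] as vertices, two of them adjacent if they are disjoint. Assume 2 ≤ k < n/2. Let c(n,k) be the largest m for which the k-subsets of [n] have a cyclic ordering in which any m consecutive sets are pairwise disjoint. Thus c(n,k) ≥ m means that K(n,k) contains the (m−1)-th power of a Hamilton cycle.

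Such an ordering A₁, A₂, … requires mk ≤ n, and mk = n would force A_{i+m} = A_i. Hence

$$c(n,k)\le \lceil n/k\rceil-1. \tag{1}$$

### Previous results

Merino, Mütze and Namrata [9] proved that c(n,k) ≥ 2 unless (n,k) = (5,2). Bradač and Janzer [2] strengthened this when n−2k exceeds a large absolute constant. In that range they showed that K(n,k) is Hamilton-connected and has many edge-disjoint Hamilton cycles. Neither result gives higher powers.

Katona [7] conjectured that

$$c(n,k)\ge\lfloor n/k\rfloor-1 .$$

This is one of the open problems in [9], where it is also suggested that equality may hold in (1); see also [1, Conjecture 1.2]. The following was known.

* For k = 2, Katona proved his conjecture. Brualdi, Kiernan, Meyer and Schroeder [3] showed that c(n,2) = ⌊n/2⌋−1, so equality in (1) can fail.
* For general k, the lower bounds have order n/k². They are due to Katona [7] (conditionally), Mammoliti [8] (for k | n), and Dankovics (as reported in [1]).
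* Bellmann and Schülke [1, Conjecture 1.3] stated the weaker conjecture that for each r there is a constant c_r such that n ≥ c_r k suffices for the r-th power. To our knowledge this was open even for r = 2.

### New results

Logarithms are natural unless a base is shown.

**Theorem 1.** *There are absolute constants C and n₀ with the following property. Let n ≥ n₀, let k, m ≥ 2, and put t = n − mk. Then K(n,k) contains the (m−1)-th power of a Hamilton cycle if any one of the following holds:*

* *(a) t ≥ 7m;*
* *(b) k ≥ C log n and t ≥ C log n;*
* *(c) t ≥ 500 k³ n^{3/(k+2)} log² n.*

**Corollary 2.** *Let n ≥ n₀ and 2 ≤ k < n/2.*

1. *We have c(n,k) ≥ ⌊n/(k+7)⌋.*
2. *If k ≥ C log n, then Katona's conjecture holds. Moreover, c(n,k) = ⌈n/k⌉−1 unless the remainder of n modulo k lies in [1, C log n).*
3. *We have c(n,k) = (1−o(1)) n/k as n/k → ∞, uniformly in k.*

Part 1 proves the conjecture of Bellmann and Schülke, with c_r = max{n₀, 8(r+1)}. Part 2 determines c(n,k) for all but O(X log² X) of the roughly X²/4 pairs with 2k < n ≤ X.

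The method also replaces the large constant in the Hamilton-connectedness result of [2] by 14, for large n (Proposition 11).

We do not prove Katona's conjecture exactly for 3 ≤ k < C log n; there we obtain its asymptotic form. Our constants are large: C = 5·10⁶ works. We also do not reprove [9] for n ≤ 2k+13, where for large n the first power is already optimal by (1).

### Method

We build a long random cyclic word over [n] in which any n−1 consecutive letters are distinct, and cut it into short blocks. Sets read from disjoint nearby positions are automatically disjoint. Each block offers many choices of sets, so it remains to solve a matching problem in which every k-set is chosen exactly once.

For (b), we solve most of this problem by the standard combination of a semi-random matching and a random reserve, and finish with Hall's theorem. The required expansion comes from passing a spectral gap to random submatrices, an idea used for Hamiltonicity in [5].

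## 2. Tools

Throughout, n is sufficiently large and N = $\binom nk$ ≤ 2ⁿ. We write ‖·‖ for the operator norm and σ₂ for the second largest singular value. Recall that σ₂(B) ≤ ‖B−B′‖ whenever B′ has rank at most one.

**Lemma 3.** *Let X₁,…,X_K be random positive semidefinite D×D matrices of norm at most b. Suppose they can be split into three families, each consisting of mutually independent matrices. Let X = ΣX_j, μ ≥ ‖𝔼X‖ and 0 < γ ≤ 1. Then*

$$\mathbb P(\|X-\mathbb EX\|>\gamma\mu)\le 6D\exp\!\big(-\gamma^2\mu/(20b)\big).$$

*Proof.* Put Y_j = X_j − 𝔼X_j. Then ‖Y_j‖ ≤ b and 𝔼Y_j² ≼ 𝔼X_j² ≼ b𝔼X_j. For the sum over one family, the matrix Bernstein inequality [10, Theorem 1.4] gives

$$\mathbb P\Big(\Big\|\sum Y_j\Big\|\ge u\Big)\le 2D\exp\Big(-\frac{u^2/2}{b\mu+bu/3}\Big).$$

Take u = γμ/3 and add the three bounds. ∎

We often use the scalar case D = 1.

**Lemma 4** (Ehard, Glock and Joos [4, Theorem 1.2], with r = 3 and δ = 1/2). *Let Δ be sufficiently large. Let H be a 3-uniform hypergraph with degrees at most Δ, codegrees at most Δ^{1/2}, and at most exp(Δ^{1/810000}) edges. Consider at most exp(Δ^{1/810000}) weight functions ω: E(H) → ℝ_{≥0}, each satisfying ω(E(H)) ≥ Δ^{3/2} max_e ω(e). Then H has a matching 𝓜 such that, for each of them,*

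$$\omega(\mathcal M)=(1\pm\Delta^{-1/900})\,\omega(E(H))/\Delta .$$

**Lemma 5** (Haxell [6]). *Suppose a graph has maximum degree at most Δ, where Δ > 0, and its vertices are partitioned into classes of size at least 2Δ. Then some independent set contains one vertex from each class.*

**Lemma 6.** *Let 0 < ε < 1/3 and d > 0. Let G be a bipartite graph with sides of equal size and all degrees (1±ε)d. If its biadjacency matrix B satisfies σ₂(B) < (1−3ε)d, then G has a perfect matching.*

*Proof.* Otherwise, by Hall's theorem, some set X in one side has a neighbourhood Y with |Y| < |X|. Let X′ and Y′ be the complements of X and Y in their sides. Then e(X,Y′) = 0 and |X′| < |Y′|. All four sets are nonempty, because all degrees are positive. We have

$$e(X,Y)\ge(1-\varepsilon)d|X|\ge(1-\varepsilon)d\sqrt{|X||Y|},$$

$$e(X',Y')\ge(1-\varepsilon)d|Y'|\ge(1-\varepsilon)d\sqrt{|X'||Y'|}.$$

Summing degrees over Y gives e(X′,Y) ≤ 2εd|Y|. Summing over X′ gives e(X′,Y) ≤ 2εd|X′|. Hence e(X′,Y) ≤ 2εd√(|X′||Y|).

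Compress B to the normalised indicator vectors of X, X′ and of Y, Y′. The result is a triangular 2×2 matrix with diagonal entries at least (1−ε)d and off-diagonal entry at most 2εd. Both its singular values are at least (1−3ε)d. So σ₂(B) ≥ (1−3ε)d, a contradiction. ∎

The next lemma is the standard spectral bound for inclusion matrices.

**Lemma 7.** *Let s ≥ 1, k+s < n and P = $\binom{k+s}{k}$. Let U be a uniformly random (k+s)-subset of [n]. Let v ∈ ℝ^N be the indicator vector of the k-subsets of U, and put w = v − (P/N)**1**. Then*

$$\|\mathbb E\,ww^{\mathsf T}\|\le(1-1/n)P^2/N .$$

*Proof.* Let I_j be the inclusion matrix with rows indexed by (j+1)-sets and columns by j-sets. Both I_j and its transpose map constant vectors to constant vectors and **1**^⊥ into **1**^⊥. Direct counting gives

$$I_j^{\mathsf T}I_j=I_{j-1}I_{j-1}^{\mathsf T}+(n-2j)\,\mathrm{Id}.$$

By induction, the largest eigenvalue of I_jᵀI_j on **1**^⊥ is j(n−j−1). Its eigenvalue on **1** is (j+1)(n−j). The ratio is at most j/(j+1).

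Now 𝔼vvᵀ is a scalar multiple of FᵀF, where F = I_{k+s−1}⋯I_k, and its eigenvalue on **1** is P²/N. Its norm on **1**^⊥ is therefore at most (k/(k+s))P²/N ≤ (1−1/n)P²/N. Finally, w is the projection of v onto **1**^⊥. ∎

## 3. A random cyclic word

Let T ≥ 3n and K = ⌊T/n⌋. A *row* is a listing of [n] in some order. Choose independent uniformly random rows π₁,…,π_K, with indices modulo K.

We transform π_j into π_{j+1} in n steps: in step i, move the letter π_{j+1}(i) to the end of the current row. The *j-th segment* is the concatenation of the n rows that are current just before these steps. In particular, it starts with π_j. Put T−Kn further copies of π₁ at the start of the first segment.

Concatenating the segments cyclically gives a random cyclic word of length Tn. Each segment has fewer than 2n rows. A *block* is a fixed interval of at most n−1 positions.

**Lemma 8.** *The word has the following properties.*

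* *(W1) Any n−1 consecutive letters are distinct.*
* *(W2) Every block carries a uniformly random sequence of distinct letters.*
* *(W3) Take disjoint blocks, and associate with each a positive semidefinite matrix determined by its letters. Let X_j be the sum over the blocks starting in segment j. Then X₁,…,X_K satisfy the independence hypothesis of Lemma 3. If each block's matrix has norm at most b, then ‖X_j‖ ≤ 2n²b.*

*Proof.* From one row to the next, each letter moves at most one place to the left. Successive occurrences of a letter are thus at distance at least n−1, which proves (W1).

The distribution of the word is invariant under permutations of the alphabet. Together with (W1), this gives (W2).

A block starting in segment j ends no later than the first row of segment j+1. So X_j depends only on π_j and π_{j+1}. The edges of a K-cycle split into three matchings, which gives the three families. A segment has at most 2n² positions, which gives the norm bound. ∎

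## 4. Blocks that supply one set

A *single* is a block of length k+s. It may supply any k-subset of its letters. Given h ≤ N disjoint singles, put

$$P=\binom{k+s}{k},\qquad \delta=h/N,\qquad d=\delta P .$$

Let G be the bipartite graph joining each single to the P sets it may supply. Let B be its h×N biadjacency matrix. Put W = B − (P/N)J, where J is the all-ones matrix.

**Lemma 9.** *If 0 < γ ≤ 1 and γ²d ≥ n^{10/3}, then with probability 1−o(1):*

* *(S1) every k-set has degree (1±γ)d in G;*
* *(S2) ‖W‖² ≤ (1+γ)(1−1/n)dP.*

*Proof.* By (W2), a given k-set has expected degree hP/N = d. By (W3) and Lemma 3, (S1) fails with probability at most 6N exp(−γ²d/(40n²)) = o(1).

The matrix WᵀW is a sum, over the singles, of matrices wwᵀ distributed as in Lemma 7. Each has norm at most P, and the expectation of the sum has norm at most μ = (1−1/n)dP. By (W3) and Lemma 3, (S2) fails with probability at most 6N exp(−γ²d/(80n²)) = o(1). ∎

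**Proposition 10.** *If n ≥ m(k+6)+2 and $\binom{k+6}{6}$ ≥ n^{11/2}, then c(n,k) ≥ m.*

*Proof.* Take s = 6 and arrange h = N singles around a cycle. Insert fewer than n unused positions between them so that the total length is divisible by n. Since N ≥ P ≥ n^{11/2}, we can keep at least m singles between successive unused positions, and the total length exceeds 3n². Any m consecutive singles then lie in an interval of length at most m(k+6)+1 ≤ n−1.

Write the random word on these positions. Lemma 9 applies with d = P and γ = 1/(10n), so we may fix a word satisfying (S1) and (S2). All degrees in G are (1±γ)P, and

$$\sigma_2(B)\le\|W\|\le\Big(1+\frac\gamma2-\frac1{2n}\Big)P=(1-4.5\gamma)P. \tag{2}$$

By Lemma 6, G has a perfect matching. List the k-sets in the cyclic order of their singles. By (W1), any m consecutive sets are pairwise disjoint. ∎

**Proposition 11.** *If n is sufficiently large and n ≥ 2k+14, then K(n,k) is Hamilton-connected.*

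*Proof.* Bradač and Janzer [2, Section 1.1] proved this when n−2k is at least an absolute constant. We may therefore assume that n−2k is bounded, so $\binom{k+6}{6}$ ≥ n^{11/2}. By symmetry, it suffices to find, for each 0 ≤ i < k, one Hamilton path whose ends share exactly i elements.

Repeat the preceding construction with m = 2, using h = N−2 singles and one extra block of length 2k−i. Let A and A′ be the sets of the first k and the last k letters of the extra block. Then |A∩A′| = i.

Fix a word as in Lemma 9 and delete A and A′ from G. The remaining graph is balanced, has all degrees (1±1.1γ)P, and still satisfies the bound on σ₂ in (2). Lemma 6 gives a perfect matching, and hence a Hamilton path from A′ through the singles to A. ∎

## 5. Proof of Theorem 1(b)

Each single wastes s positions. We now make singles rare, and supply the other sets from blocks that waste nothing. Put

$$s=\lceil10^6\log_2 n\rceil,\qquad Q=\binom{2s}{s}\ge n^{10^6},\qquad \gamma=n^{-10},\qquad \rho=n^{-3}.$$

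With C = 5·10⁶, the hypotheses give k > s and t ≥ 3s+2. In particular, Q ≤ P ≤ N ≤ 2ⁿ.

### Step 1: the layout

A *double* is a block of length 2k. If its letters are y₁,…,y_{2k}, put F = {y_{k−s+1},…,y_{k+s}}. An *option* of the double is an ordered pair

$$\big(\{y_1,\dots,y_{k-s}\}\cup S,\ \ (F\setminus S)\cup\{y_{k+s+1},\dots,y_{2k}\}\big),\qquad S\subseteq F,\ |S|=s .$$

There are Q options. Since k > s, the 2Q sets occurring in them are distinct.

Let h be the largest integer with h ≤ N/n and h ≡ N (mod 2). Then 1/(2n) ≤ δ ≤ 1/n. Arrange h singles and (N−h)/2 doubles around a cycle, with at least ⌊(n−1)/2⌋ doubles between successive singles. Add one unused position after each of fewer than n singles, so that the total length is divisible by n. Write the random word on these positions.

Suppose we choose one k-set from each single and one option from each double. This gives a cyclic list of N sets, read from pairwise disjoint sets of positions. Any m consecutive sets include at most one from a single. A set from a double extends at most s positions beyond its own half of the double. So any m consecutive sets are read from an interval of length at most

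$$mk+(s+1)+2s\le n-1 .$$

By (W1), they are pairwise disjoint. **It remains to make the choices so that all N sets are distinct.**

### Step 2: fixing the word

Let H be the 3-uniform hypergraph whose vertices are the doubles and the k-sets. It has an edge {z,A,A′} for every option (A,A′) of every double z. We claim that, with probability 1−o(1), properties (S1), (S2) and the following all hold:

* (S3) every k-set has degree (1±γ)(1−δ)Q in H;
* (S4) all codegrees in H are at most n⁴.

Properties (S1) and (S2) follow from Lemma 9.

By (W2), the expected degree of a k-set in H is ((N−h)/2)·2Q/N = (1−δ)Q. Each double contributes at most 1. So (W3), Lemma 3 and a union bound give (S3).

A codegree involving a double is at most 1, and intersecting k-sets have codegree 0. By symmetry, two disjoint k-sets have expected codegree at most Q/$\binom{n-k}{k}$ ≤ Q/P ≤ 1. Apply (W3) and Lemma 3 with μ = n⁴/2 and relative error 1. The codegree exceeds n⁴ with probability at most 6 exp(−n²/80). There are at most 4ⁿ pairs, so (S4) follows.

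Fix a word satisfying (S1)–(S4).

### Step 3: two reserves

Choose families R′ ⊆ R of k-sets at random. Independently for each k-set, put it in R′ with probability ρ and in R∖R′ with probability δ−ρ. A subscript on B or W denotes restriction to the indicated columns. We claim that, with probability 1−o(1):

* (R1) every single has (1±γ)d neighbours in R and at most 2ρP neighbours in R′;
* (R2) every vertex of H₀ := H − R has degree (1±3γ)(1−δ)²Q in H₀;
* (R3) every double has at least ρ²Q/2 options with both sets in R′;
* (R4) ‖W_R‖ ≤ (1+γ)(1−1/(2n))d.

The counts in (R1) and (R3), and the degrees of doubles in (R2), are binomial. Here we use that different options of one double share no set.

A k-set A ∉ R has degree Σ_{A′} codeg_H(A,A′)·1[A′∉R] in H₀. The summands are independent and at most n⁴. By (S3), the sum has mean (1±γ)(1−δ)²Q.

For (R4), let u_A be the column of W indexed by A. By (S1),

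$$\|u_A\|^2\le\deg_G(A)+h(P/N)^2\le3d .$$

Also W_R W_Rᵀ = Σ_A 1[A∈R] u_A u_Aᵀ has expectation δWWᵀ. By (S2), this expectation has norm at most μ = (1+γ)(1−1/n)d². If the deviation is at most γμ, then (R4) holds.

In each case Lemma 3 bounds the failure probability by 6·2ⁿ exp(−n²), since P ≥ Q ≥ n^{10⁶}. There are O(2ⁿ) events, so the claim follows. Fix such R and R′.

### Step 4: filling almost all doubles

Put Δ = (1+3γ)(1−δ)²Q, so that Q/2 ≤ Δ ≤ Q. Consider the following subsets Y of V(H₀):

* for each single, its neighbours in G outside R;
* for each k-set A, the doubles that have an option containing A.

There are at most 2N such sets, and each has size at least Q/2 by (R1) and (S3). Define ω_Y(e) = |e∩Y| ≤ 2. By (R2),

$$\omega_Y(E(H_0))\ge(1-6\gamma)\Delta|Y|\ge2\Delta^{3/2}.$$

The hypergraph H₀ has at most 4ⁿ edges and codegrees at most n⁴ ≤ Δ^{1/2}. Also Δ^{1/810000} ≥ n^{1.2} and Δ^{−1/900} ≤ γ. So Lemma 4 gives a matching in H₀ that covers all but at most 7γ|Y| vertices of every Y. Use its edges as the options of the doubles it covers.

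Let L be the family of k-sets outside R that remain uncovered. Then:

* (M1) every single has at most 7γP neighbours in L;
* (M2) every k-set occurs in options of at most 7γQ unfilled doubles.

### Step 5: filling the remaining doubles

Form a graph whose vertices are the edges {z,A,A′} of H with z unfilled and A, A′ ∈ R′. Join two of them if they share a k-set. By (M2), the maximum degree is at most 14γQ.

Partition the vertices according to z. By (R3), each unfilled double has a class of size at least ρ²Q/2 ≥ 28γQ. Lemma 5 therefore fills all remaining doubles with distinct sets from R′.

### Step 6: filling the singles

The doubles have used exactly N−h distinct sets. The family Z of unused sets thus has size h. It has the form Z = R″ ∪ L, where R∖R′ ⊆ R″ ⊆ R.

Consider the subgraph of G between the singles and Z. Members of Z have degree (1±γ)d by (S1). By (R1) and (M1), each single has degree between (1−γ)d − 2ρP and (1+γ)d + 7γP. Since P ≤ 2nd, all degrees are (1±ε)d with ε = 5n⁻².

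The squared norm of a nonnegative matrix is at most its largest row sum times its largest column sum. Hence

$$\|B_L\|^2\le7\gamma P\cdot2d\le28\gamma n\,d^2 .$$

The matrix B_Z = [B_{R″} | B_L] differs from [W_{R″} | B_L] by a matrix of rank at most one. By (R4),

$$\sigma_2(B_Z)\le\|W_R\|+\|B_L\|\le\Big(1-\frac1{2n}+O(n^{-4})\Big)d<(1-3\varepsilon)d .$$

Lemma 6 matches Z perfectly to the singles. Every k-set has now been chosen exactly once. By Step 1, this proves Theorem 1(b). ∎

## 6. Proof of Theorem 1(c)

For small k a block offers too few choices, so we use the random word on groups of elements instead. Put

$$q=\lceil n^{3/(k+2)}\log n\rceil,\qquad \ell=\lceil n/q\rceil,\qquad \Lambda=q^{k-1},\qquad \eta=2k^3/\ell .$$

Since n ≥ t, the hypothesis gives ℓ ≥ 20k³. Hence η ≤ 1/10 and ℓq ≤ 2n. Also

$$\Lambda=q^{k+2}/q^3\ge(n/q)^3\log^4n\ge2\ell^3\log n. \tag{3}$$

Add fewer than q dummy elements to [n], and split the resulting ground set into ℓ groups of size q. A *type* is a set of k groups. Each union bound below is over at most (2n)^k events, each of probability at most 6n^{−3k}.

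### Step 1: splitting the k-sets into matchings

Call a k-set *transversal* if it meets k different groups. Identify the transversal sets of a given type with ℤ_q^k. The cosets of the diagonal subgroup partition them into Λ families of q pairwise disjoint sets. Call these families *full matchings*.

Since ℓ ≥ k², the number of non-transversal sets is at most

$$\frac{(\ell q)^k}{k!}-\binom\ell kq^k\le\frac{k^2}{\ell}\binom\ell kq^k .$$

Assign each of them independently to a uniformly random type containing all the groups it meets.

Fix a type τ and an element x in one of its groups. By symmetry, the expected number of non-transversal sets that contain x and are assigned to τ is at most k²Λ/ℓ. By Lemma 3 and (3), we can fix an assignment in which this number is at most 2k²Λ/ℓ for all τ and x. Greedy colouring then splits the non-transversal sets assigned to τ into at most 2k³Λ/ℓ = ηΛ matchings.

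All k-sets are now partitioned into matchings. Each type has Λ full matchings and at most ηΛ others, and all of them lie in the union of its groups.

### Step 2: a cyclic sequence of types

Take the random word of Section 3 over the alphabet of the ℓ groups, with a number T of rows divisible by k. Cut it into consecutive blocks of length k, called *cells*. Each cell carries a uniformly random type. By (W1), any w = ⌊(ℓ−1)/k⌋ consecutive cells carry pairwise disjoint types.

The expected number of cells of a given type is λ = Tℓ/(k$\binom{\ell}{k}$). Increasing T by k increases λ by at most 1, and ηΛ ≥ 1. So we can choose T with

$$(1+2\eta)\Lambda\le\lambda\le(1+3\eta)\Lambda .$$

Then T ≥ Λ ≥ 3ℓ, as Section 3 requires.

Each letter occurs once per row, so at most 2ℓ cells of a given type start in any segment. Apply Lemma 3 with b = 2ℓ, μ = 2Λ and relative error η/2. By (3), the number of cells of the type differs from λ by more than ηΛ with probability at most

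$$6\exp\!\big(-k^6\Lambda/(20\ell^3)\big)\le6n^{-3k}.$$

Fix a word in which every type has between (1+η)Λ and (1+4η)Λ cells.

### Step 3: placing the matchings

Mark each cell independently with probability 8η. The expected number of marked cells of a given type is at least 8ηΛ. The expected number among w consecutive cells is at most 16k². Apply Lemma 3 to both counts, taking μ = 100k² log n for the second. We obtain a marking such that:

* every type has at least 4ηΛ marked cells, and hence at most Λ unmarked cells;
* any w consecutive cells include at most 200k² log n marked cells.

For each type, place its matchings in distinct cells of that type, so that every unmarked cell receives a full matching. There are enough cells and enough full matchings to do this. Some marked cells may remain empty.

List the sets cell by cell, and delete those containing a dummy element. This is a cyclic ordering of all k-subsets of [n].

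The sets in any w consecutive cells were pairwise disjoint, so fewer than q of them were deleted. Since w ≥ ℓ/k − 1, the number of sets remaining in any w−1 consecutive cells is at least

$$q(w-2-200k^2\log n)\ \ge\ \frac nk-q(3+200k^2\log n)\ \ge\ \frac nk-500k^2n^{3/(k+2)}\log^2n\ \ge\ m .$$

Hence any m consecutive sets lie within w consecutive cells, and so are pairwise disjoint. ∎

## 7. Proofs of Theorem 1(a) and Corollary 2

*Proof of Theorem 1(a).* Suppose t ≥ 7m. Then m ≤ n/(k+7), so t ≥ 7n/(k+7). There are three cases.

* If k < C log n, then t = Ω(n/log n). The threshold in (c) is O(n^{3/4} log⁵ n), so (c) applies.
* If k ≥ C log n and t ≥ C log n, then (b) applies.
* If t < C log n, then m < (C log n)/7, so k = (n−t)/m ≥ n/(C log n). Thus $\binom{k+6}{6}$ ≥ n^{11/2}. Also t ≥ 7m ≥ 6m+2, so Proposition 10 applies. ∎

*Proof of Corollary 2.* Lower bounds c(n,k) ≥ m with m ≤ 1 are trivial. Part 1 is Theorem 1(a) with m = ⌊n/(k+7)⌋.

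For part 2, taking m = ⌊n/k⌋−1 gives t ≥ k ≥ C log n, so (b) applies. For m = ⌈n/k⌉−1, the value of t is k if k divides n, and is the remainder of n modulo k otherwise. So (b) and (1) give the stated equality.

For part 3, use part 2 when k ≥ C log n. When k < C log n, Theorem 1(c) gives c(n,k) ≥ (1 − O(n^{−1/4} log⁵ n)) n/k. The matching upper bound is (1). ∎
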